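\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\hU}{\widehat U}
\newcommand{\hF}{\widehat F}
\newcommand{\hJ}{\widehat J}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sing}{Sing}
\newenvironment{thm}{{\bf Theorem.\ }\em}{\par}
\newenvironment{lem}{{\bf Lemma.\ }\em}{\par}
\newenvironment{prop}{{\bf Proposition.\ }\em}{\par}
\newenvironment{claim}{{\bf Claim.\ }\em}{\par}

\begin{document}

\title{Higher Gaudin Hamiltonians for Kac--Moody algebras}
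\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct higher Hamiltonians of the Gaudin model for every symmetrizable Kac--Moody algebra and every regular twist. They quantize the spectral invariants of the Lax matrix, and their joint eigenvalues are Miura opers given by Baxter polynomials. For the zero twist we obtain commuting Hamiltonians on all multiplicity spaces of tensor products of integrable highest weight modules.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fg$ be a symmetrizable Kac--Moody algebra with Cartan subalgebra $\fh$ and Casimir tensor $\Omega$. The Gaudin model with twist $\chi\in\fh$ and distinct points $z_1,\dots,z_N\in\C$ is given by the commuting operators
\begin{equation}\label{Hj}
H_j=\chi^{(j)}+\sum_{l\ne j}\frac{\Omega^{(jl)}}{z_j-z_l}
\end{equation}
on a tensor product of $N$ highest weight modules. If $\dim\fg<\infty$, these operators lie in a large commutative algebra which quantizes the spectral invariants of the Lax matrix. This is due to B.~Feigin, E.~Frenkel and N.~Reshetikhin~\cite{FFR} for $\chi=0$, and to L.~Rybnikov~\cite{R1} and Feigin, Frenkel and V.~Toledano Laredo~\cite{FFT} in general. The algebra comes from the centre at the critical level, hence from invariant polynomials. An affine algebra already has no higher Casimir operators~\cite{CI}, and the construction of higher Hamiltonians for infinite-dimensional $\fg$ has been an open problem. For affine $\fg$, Feigin and Frenkel~\cite{FF} conjectured that the spectral invariants can still be quantized, with a spectrum described by affine opers. In this paper we solve the quantization problem for all symmetrizable $\fg$ and all regular $\chi$.

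To our knowledge, only quadratic Hamiltonians were available for general $\fg$: the $H_j$ and the dynamical Hamiltonians of G.~Felder, Y.~Markov, V.~Tarasov and A.~Varchenko~\cite{FMTV}. Cubic Hamiltonians for $\widehat{\mathfrak{sl}}_n$ were found by S.~Lacroix, B.~Vicedo and C.~Young~\cite{LVY2}. For $\widehat{\mathfrak{sl}}_2$, quartic ones appear in~\cite{FY,KLT}, and the first orders of the non-local ones in~\cite{GLVW}. A free field approach is begun in~\cite{Y}. Related commutative algebras are known in quantum toroidal algebras of type $A$~\cite{FJM} and in Yangians of quivers~\cite{MO}. Varchenko~\cite{V} defined commuting operators on individual weight spaces by means of critical sets of master functions.

Our method comes from M.~Gorelik's description~\cite{G} of a generic Verma module at the critical level, which follows J.-M.~Ku~\cite{Ku}. There a commutative algebra is obtained by lifting Cartan currents through a Harish-Chandra projection, with no use of invariant polynomials. We show that such lifts exist when $\fg$ is infinite-dimensional (see~\ref{conn}).

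\subsection{Main result}\label{main}
Write $\fg=\fn_-\oplus\fh\oplus\fn_+$ and identify $\fh^*$ with $\fh$ by the invariant form. Let $\alpha_i$, $i\in I$, be the simple roots, and let $(\rho,\alpha_i)=\frac12(\alpha_i,\alpha_i)$. Choose an orthonormal basis $h_k$ of $\fh$ and dual bases $e_b,f_b$ of $\fn_\pm$, of weights $\pm\alpha_b$. Set
$$\Omega=\sum_kh_k\otimes h_k+\sum_b(e_b\otimes f_b+f_b\otimes e_b),\qquad
C=\tfrac12\sum_kh_k^2+\rho+\sum_bf_be_b .$$
For $a\in\fg$ put $a[n]=at^n$ and $a(z)=\sum_{n\ge0}a[n]z^{-n-1}$. We filter $U(\fg[t])$ by $\deg a[n]=n+1$.

Let $\hU_0$ be the weight zero part of the usual completion of $U(\fg[t])$, and let
$$\HC:\hU_0\to\cS:=S(\fh[t])$$
be the Harish-Chandra homomorphism (see~\ref{compl}). Set
$$H:=\chi[1]+C,\qquad \cA_\chi:=\{X\in\hU_0\mid [H,X]=0\}.$$
We call $\chi$ {\em regular} if $(\chi,\alpha)\ne0$ for every root $\alpha$.

\subsubsection{}\label{thm1}
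\begin{thm}
Let $\chi$ be regular.
\begin{enumerate}
\item[(i)] The map $\HC:\cA_\chi\to\cS$ is an algebra isomorphism. In particular, $\cA_\chi$ is a maximal commutative subalgebra of $\hU_0$.
\item[(ii)] For $0\neq\xi\in\fh$ the element $u_{\xi,n}:=\HC^{-1}(\xi[n])$ has degree $n+1$.
\item[(iii)] Put $u_\xi(z)=(\chi,\xi)+\sum_{n\ge0}u_{\xi,n}z^{-n-1}$ and $u(z)=\sum_kh_k\otimes u_{h_k}(z)$. On a tensor product of evaluation modules at $z_1,\dots,z_N$ one has
\begin{equation}\label{miura}
\tfrac12\bigl(u(z),u(z)\bigr)-\bigl(\rho,u'(z)\bigr)
=\tfrac12(\chi,\chi)+\sum_j\Bigl(\frac{C^{(j)}}{(z-z_j)^2}+\frac{H_j}{z-z_j}\Bigr).
\end{equation}
\end{enumerate}
\end{thm}

A closed formula for $u_\xi(z)$ is given in~(\ref{psi}) and~(\ref{u}).

\subsubsection{}\label{thm2}
The classical Lax matrix is
$$\cL(z)=\chi+\sum_kh_k\otimes h_k(z)+\sum_b\bigl(e_b\otimes f_b(z)+f_b\otimes e_b(z)\bigr),$$
where the second tensor factors are treated as commuting variables. For regular $\chi$ it is formally conjugate to an $\fh$-valued series $\bar u(z)$ (see~\ref{lax}). The coefficients of $\bar u(z)$ are the {\em spectral invariants}.

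\begin{thm}
Let $\chi$ be regular.
\begin{enumerate}
\item[(i)] The symbol of $u_{\xi,n}$ is the coefficient of $z^{-n-1}$ in $(\xi,\bar u(z))$.
\item[(ii)] Let $\dim\fg=\infty$ and let $\xi$ be regular. For any $N\ge1$ and any $z_1,\dots,z_N$, the images of $u_{\xi,1},u_{\xi,2},\dots$ in the completion of $U(\fg)^{\otimes N}$ have PBW degrees $2,3,\dots$ and are algebraically independent.
\end{enumerate}
\end{thm}

For $N=1$ this quantizes the shift of argument subalgebra of $\fg$.

\subsubsection{Spectrum}\label{thm3}
Let $V=V_1(z_1)\otimes\dots\otimes V_N(z_N)$, where $V_j$ is any highest weight module, of highest weight $\lambda_j$. Put
$$\lambda(z)=\sum_j\frac{\lambda_j}{z-z_j},\qquad \mu=\sum_j\lambda_j-\sum_im_i\alpha_i\quad(m_i\in\mathbb Z_{\ge0}).$$

\begin{thm}
Let $\chi$ be regular.
\begin{enumerate}
\item[(i)] There are monic polynomials $Q_i(z)$ of degree $m_i$, with coefficients in the subalgebra of $\End V_\mu$ generated by the $u_{\xi,n}$, such that on $V_\mu$
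$$u(z)=\chi+\lambda(z)-\sum_i\alpha_i\,Q_i'(z)Q_i(z)^{-1}.$$
\item[(ii)] Let $\omega\in V_\mu$ be the Bethe vector of a solution $w_1,\dots,w_m$ of the Bethe equations, with colours $i_1,\dots,i_m$ (see~\ref{bethe}). Then
\begin{equation}\label{eigen}
u(z)\,\omega=\Bigl(\chi+\lambda(z)-\sum_p\frac{\alpha_{i_p}}{z-w_p}\Bigr)\omega .
\end{equation}
\end{enumerate}
\end{thm}

By (i), every joint eigenvalue has the form~(\ref{eigen}), possibly with coinciding points, whether or not the eigenvector is a Bethe vector. By~(\ref{miura}), the function $\frac12(u,u)-(\rho,u')$ has no poles outside the $z_j$. At a point $w_p$ distinct from all the other points, this condition is the Bethe equation.

\subsubsection{Non-regular twists}\label{thm4}
Put $c(\mu)=\frac12(\mu,\mu+2\rho)$. Call $\mu$ {\em non-resonant} if $c(\mu)$ is not an eigenvalue of $C$ on any $V_\nu$ with $\nu>\mu$. This holds if $\sum_j\lambda_j$ is in general position. It also holds whenever the $V_j$ are integrable and $\mu$ is dominant. Let $\Sing V_\mu$ be the space of singular vectors in $V_\mu$.

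\begin{thm}
\begin{enumerate}
\item[(i)] Let $\chi=0$ and let $\mu$ be non-resonant. Formula~(\ref{u}), with $\psi$ given by~(\ref{psi0}), defines commuting operators $u_{\xi,n}$ on $\Sing V_\mu$. They satisfy~(\ref{miura}) and both parts of Theorem~\ref{thm3}.
\item[(ii)] Let $\fg$ be affine with minimal imaginary root $\delta$, and let $(\mu,\delta)\ne0$. Assume that the sums of positive roots orthogonal to $\chi$ are exactly the multiples of $\delta$. Then $u(z)|_{V_\mu}$, as a rational function of $z$, specializes to this $\chi$. Its values commute and satisfy~(\ref{miura}) and~(\ref{eigen}).
\end{enumerate}
\end{thm}

\subsection{Connection with Verma modules at the critical level}\label{conn}
Let $\fg$ be finite-dimensional. By~\cite{Ku,G}, the singular vectors of a generic critical Verma module over the affinization of $\fg$ form an algebra, and a Harish-Chandra projection identifies it with $S(t^{-1}\fh[t^{-1}])$. The lift of a Cartan current $\xi t^{-m}$ is obtained by pairing the currents of $\C\xi+\fn_\pm$ with the values of a uniquely determined map $\psi$.

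Theorem~\ref{thm1}\,(i) is the analogue of that isomorphism, and~(\ref{u}) is the analogue of that formula. In~\cite{G} the map $\psi$ is defined by equivariance under a subalgebra of the affinization. The critical level enters as a trace over $\fg$, which diverges in our setting. We define $\psi$ instead by a linear equation involving only $\Omega$.

For finite-dimensional $\fg$, lifts of Cartan currents in the presence of a twist appear in~\cite{Fe}. The description of the Gaudin algebra as the centralizer of one quadratic element goes back to Rybnikov~\cite{R2}.

\subsection{Affine Lie algebras}
For affine $\fg$ the Lax matrix is a connection on a circle, and $\bar u(z)$ is its constant normal form. So Theorem~\ref{thm2} quantizes the invariants of the monodromy. Theorem~\ref{thm4}\,(ii) concerns twists of AKNS type.

Lacroix, Vicedo and Young~\cite{LVY1} predicted Hamiltonians, labelled by the exponents $j$ of $\fg$, whose eigenvalues on Bethe vectors are hypergeometric integrals of certain differential polynomials $v_j$ in the function~(\ref{eigen}). Substitute the operator $u(z)$ into these integrals, with contours avoiding its poles. By Theorems~\ref{thm3} and~\ref{thm4}, this gives commuting operators with the predicted eigenvalues.

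We do not prove their further conjecture that such operators come from densities of degree $j+1$. We also make no claim that the Bethe vectors form a basis.

\subsection{Outline of the proof}
In Section~\ref{towards} we reduce Theorem~\ref{thm1} to the existence of lifts for generic $\chi$ and the injectivity of $\HC$ on $\cA_\chi$.

To construct the lifts we add one point $z$ to the model and place there the Verma module $M(x\xi)$, where $x$ is a parameter. At $x=0$ this module has a trivial quotient, and the kernel of the quadratic Hamiltonian at $z$ projects isomorphically onto the original space of states. The inverse map is $\psi$. The first order perturbation in $x$ of this Hamiltonian on its kernel is $u_\xi(z)$. It commutes with $H$ because the quadratic Hamiltonians of the enlarged model commute.

The same computation with commuting variables gives Theorem~\ref{thm2}. Theorem~\ref{thm3}\,(i) is proved directly for $m_i=1$ and then by polarization. Theorem~\ref{thm4} follows by passing to a limit. Bethe vectors are treated in the last section.

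\section{Preliminaries and notation}
All spaces are complex.

\subsection{Index of notations}
$$\begin{array}{llcll}
\ref{main}&\Omega,\ C,\ H,\ \cS,\ \cA_\chi&&\ref{contra}&\Lambda^+,\ M,\ M',\ \eps\\
\ref{compl}&\hU_\nu,\ \hJ_r,\ \HC,\ \hF_\nu&&\ref{LK}&\Omega[n],\ L(z),\ K(z)
\end{array}$$

\subsection{Contragredient algebras}\label{contra}
Section~\ref{baxter} requires a class wider than Kac--Moody algebras. Let $\fh$ be a finite-dimensional space with a non-degenerate symmetric form, and let $\alpha_i\in\fh$ be linearly independent. Put $\Lambda=\sum\mathbb Z\alpha_i$ and $\Lambda^+=\sum\mathbb Z_{\ge0}\alpha_i$, with the usual order and height $\htt$. Consider the Lie algebra generated by the abelian algebra $\fh$ and by $e_i,f_i$, with relations
$$[h,e_i]=(h,\alpha_i)e_i,\qquad[h,f_i]=-(h,\alpha_i)f_i,\qquad[e_i,f_k]=\delta_{ik}\alpha_i .$$
Let $\fg$ be its quotient by the largest $\Lambda$-graded ideal meeting $\fh$ trivially. Theorems~\ref{thm1} and~\ref{thm3}\,(i) will be proved for all such $\fg$.

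We use the following facts from~\cite[Ch.~2]{K}. The form extends to a non-degenerate invariant form on $\fg$, and
\begin{equation}\label{form}
[a,a']=(a,a')\gamma\qquad(a\in\fg_\gamma,\ a'\in\fg_{-\gamma}).
\end{equation}
The tensor $\Omega$ is $\fg$-invariant, $C$ commutes with $\fg$, and $C$ acts on a tensor product by $C\otimes1+\Omega+1\otimes C$.

We identify every Verma module $M(\lambda)$ with the space $M:=U(\fn_-)$. The action of each element of $\fg$ is then affine-linear in $\lambda$. Let $\eps:M\to\C$ be the counit and $M'=\Ker\eps$. For $\lambda=0$ the map $\eps$ is a homomorphism onto the trivial module. We also write $\eps$ for $\eps\otimes1$.

Call $\chi$ {\em generic} if $(\chi,\gamma)\ne0$ for all $\gamma\in\Lambda^+\setminus\{0\}$. A generic $\chi$ acts invertibly on $M'\subset M(0)$.

\subsection{Completion}\label{compl}
Let $U=U(\fg[t])$. Let $J_r$ be the left ideal generated by the spaces $U(\fn_+[t])_\gamma$ with $\htt\gamma\ge r$. By the PBW theorem,
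\begin{equation}\label{J}
U_\nu\subset J_{\htt\nu},\qquad J_rU_\nu\subset J_{r+\htt\nu}.
\end{equation}
The completion of $U_\nu$ with respect to the $J_r$ is
$$\hU_\nu=\prod_{\gamma\in\Lambda^+}U(\fn_-[t])_{\nu-\gamma}\otimes\cS\otimes U(\fn_+[t])_\gamma .$$
By~(\ref{J}), $\hU=\bigoplus_\nu\hU_\nu$ is an algebra. Let $\hJ_r$ be the closure of $J_r$. We write $X=\sum_\gamma X_\gamma$ for the components of $X\in\hU_0$. The map $\HC(X):=X_0$ is an algebra homomorphism.

An element has degree at most $d$ if all its components do. Its symbol then lies in $\hF_\nu$, the analogous completion of $S(\fg[t])_\nu$. Symbols are compatible with products and with convergent sums of bounded degree.

\subsubsection{}\label{faith}
A module is {\em restricted} if each vector is killed by some $J_r$; we use the same term for $\fg$-modules. The algebra $\hU$ acts on restricted modules. For restricted $\fg$-modules $V_j$, the module $V_1(z_1)\otimes\dots\otimes V_N(z_N)$ is defined by $\ev(a[n])=\sum_jz_j^na^{(j)}$.

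\begin{lem}
If $X\in\hU_0$ acts by zero on all such tensor products, then $X=0$.
\end{lem}
\begin{proof}
Suppose $X\notin\hJ_r$. Modulo $\hJ_r$, the element $X$ is a finite combination of PBW monomials in the $a[n]$ with $n<N$, for some $N$. For distinct $z_1,\dots,z_N$ the map $\ev$ identifies the span of these $a[n]$ with $\fg^{\oplus N}$ and preserves weights. By the PBW theorem, $X$ does not kill the generator of $U(\fg^{\oplus N})/J_r$, where $J_r$ is defined by the total height. This module is a quotient of $(U(\fg)/J_r)^{\otimes N}$.
\end{proof}

\subsection{Operators $L(z)$ and $K(z)$}\label{LK}
Let $P$ be a restricted $\fg$-module and $V$ a restricted $\fg[t]$-module. Let $\Omega[n]$ be obtained from $\Omega$ by multiplying the second factors by $t^n$, and put $\Omega(z)=\sum_{n\ge0}\Omega[n]z^{-n-1}$. On $(P\otimes V)((z^{-1}))$ define
$$L(z)=\chi\otimes1+\Omega(z),\qquad K(z)=z\chi\otimes1+C\otimes1+\Omega[0]+1\otimes H .$$
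Thus $L(z)$ is the Hamiltonian~(\ref{Hj}) at the point $z$, and $K(z)$ is the action of $H$ on $P(z)\otimes V$.

\subsubsection{}\label{comm}
\begin{lem}
One has $[K(z),L(z)]=0$.
\end{lem}
\begin{proof}
Write $K(z)=z\chi\otimes1+1\otimes\chi[1]+\Delta(C)$. Each $\Omega[n]$ commutes with the diagonal action of $\fg$, hence with $\Delta(C)$. Therefore $[\Delta(C),L(z)]=[\Omega[0],\chi\otimes1]$. Since $[1\otimes\chi[1],\Omega[n]]=-[\chi\otimes1,\Omega[n+1]]$, we also have
$$[z\chi\otimes1+1\otimes\chi[1],\,L(z)]=[\chi\otimes1,\Omega[0]].$$
The two contributions cancel.
\end{proof}

\section{Towards the proof of Theorem~\ref{thm1}}\label{towards}

\subsection{}\label{reform}
\begin{claim}
Theorem~\ref{thm1} follows from two assertions.

(A) For generic $\chi$ there are $u_{\xi,n}\in\cA_\chi$ of degree at most $n+1$ with $\HC(u_{\xi,n})=\xi[n]$. Each component of $u_{\xi,n}$ is a finite sum of elements independent of $\chi$, each divided by at most $n$ factors $(\chi,\gamma)$ with $\gamma>0$.

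(B) For regular $\chi$ the map $\HC$ is injective on $\cA_\chi$.
\end{claim}

We prove the claim in~\ref{reg} and~\ref{sug}.

\subsubsection{}\label{reg}
Let $\chi$ be regular and $\eta$ generic. Then $\chi+s\eta$ is generic for all but countably many $s\in\C$. Consider the elements of (A) for this twist. Their components are rational in $s$, with poles of order at most $n$ at $s=0$.

Suppose that the maximal order $d$ of these poles is positive. The value of $s^du_{\xi,n}$ at $s=0$ is then a non-zero element of $\cA_\chi$ killed by $\HC$. This contradicts (B). So $u_{\xi,n}$ is regular at $s=0$, and its value is a lift of $\xi[n]$ to $\cA_\chi$ of degree at most $n+1$. The degree is exactly $n+1$, because that is the degree of $\xi[n]$.

Together with (B), this proves (i) and (ii). Maximality holds because $H\in\cA_\chi$.

\subsubsection{}\label{sug}
Consider the series
$$T(z)=\tfrac12(\chi,\chi)+\chi(z)+\tfrac12\sum_kh_k(z)^2-\rho'(z)+\sum_bf_b(z)e_b(z).$$
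On a tensor product of evaluation modules it acts by the right side of~(\ref{miura}). Apply Lemma~\ref{comm} with $P=V_j$ and with the product of the other factors as $V$. The identity is rational in $z$, and at $z=z_j$ it gives $[H,H_j]=0$. By Lemma~\ref{faith}, the coefficients of $T(z)$ lie in $\cA_\chi$.

The series $T(z)$ and the left side of~(\ref{miura}) have the same image under $\HC$. By (B) they are equal, which proves (iii).\qed

\section{Module $M(x\xi)$ and proof of~\ref{reform} (A)}\label{constr}
{\em In this section $\chi$ is generic.}

\subsection{}\label{L01}
Fix $\xi\in\fh$ and a restricted $\fg[t]$-module $V$. Take $P=M(x\xi)$, $x\in\C$, in~\ref{LK}. On $(M\otimes V)((z^{-1}))$ we can write
$$L(z)=L_0+xL_1,\qquad K(z)=K_0+xK_1+x^2K_2 .$$
Since $\eps:M(0)\to\C$ is a homomorphism,
\begin{equation}\label{epsLK}
\eps L_0=0,\qquad \eps K_0=H\eps .
\end{equation}

\subsubsection{}\label{first}
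\begin{lem}
In $M(x\xi)$ one has $\eps(a\cdot y)=x\,(a,(\ad y)\xi)$ for all $a\in\fg$ and $y\in U(\fn_-)$.
\end{lem}
\begin{proof}
This is clear for $y=1$. If $y=fy'$ with $f\in\fn_-$, then by induction
$$\eps(a\cdot y)=\eps([a,f]\cdot y')=x([a,f],(\ad y')\xi)=x(a,(\ad y)\xi).\qedhere$$
\end{proof}

\subsection{The map $\psi$}\label{mappsi}
Let $x=0$. The operator $\Omega(z)$ takes values in $(M'\otimes V)((z^{-1}))$. On that space $L_0$ is invertible, because its leading term $\chi\otimes1$ is. Hence
$$\eps:\Ker L_0\longrightarrow V((z^{-1}))$$
is bijective. Its inverse is
\begin{equation}\label{psi}
\psi(z)v=\sum_{p\ge0}\bigl(-\chi^{-1}\Omega(z)\bigr)^p(1\otimes v),
\end{equation}
where $\chi^{-1}$ acts on $M'$. Writing $\psi(z)=\sum_n\psi_nz^{-n}$, we have
\begin{equation}\label{rec}
\psi_0v=1\otimes v,\qquad\psi_{n+1}=-\chi^{-1}\sum_{k=0}^n\Omega[k]\psi_{n-k}.
\end{equation}

By Lemma~\ref{comm}, $K_0$ preserves $\Ker L_0$. So~(\ref{epsLK}) gives
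\begin{equation}\label{inter}
K_0\psi=\psi H .
\end{equation}

\subsection{The lifts}\label{lifts}
Set $u_\xi(z):=\eps L_1\psi(z)$. Write $\psi(z)=\sum_yy\otimes\psi^y(z)$, where $y$ runs over a weight basis of $M$ containing $1$. Then $\psi^1(z)=1$, and Lemma~\ref{first} gives
\begin{equation}\label{u}
u_\xi(z)=(\chi,\xi)+\sum_y\bigl((\ad y)\xi\bigr)(z)\,\psi^y(z).
\end{equation}

\subsubsection{}
\begin{prop}
The coefficients $u_{\xi,n}$ of~(\ref{u}) are elements of $\hU_0$, independent of $V$, which satisfy (A).
\end{prop}
\begin{proof}
Expand~(\ref{psi}) and~(\ref{u}) in the chosen bases. Then $u_{\xi,n}$ becomes a sum of terms
$$\frac{\mathrm{const}}{(\chi,\gamma_1)\cdots(\chi,\gamma_p)}\;a_{p+1}[k_{p+1}]\cdots a_1[k_1],\qquad\sum_l(k_l+1)=n+1 .$$
Here the $a_l$ are basis vectors of total weight zero, and $\gamma_l>0$ is the weight of $a_l\cdots a_1$. By~(\ref{J}), such a term lies in $J_{\htt\gamma_l}$ for every $l\le p$. So only finitely many terms lie outside a given $J_r$, and the sum converges in $\hU_0$. The bounds on the degree and on the denominators follow. The terms with $p\ge1$ lie in $J_1$, so $\HC(u_{\xi,n})=\xi[n]$.

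The coefficient of $x$ in Lemma~\ref{comm} is
$$K_0L_1-L_1K_0+K_1L_0-L_0K_1=0 .$$
Multiply by $\eps$ on the left and by $\psi$ on the right. The last two terms vanish, since $L_0\psi=0$ and $\eps L_0=0$. By~(\ref{epsLK}) and~(\ref{inter}), the first two give $Hu_\xi(z)=u_\xi(z)H$. This holds on every restricted $V$, so $u_{\xi,n}\in\cA_\chi$ by Lemma~\ref{faith}.
\end{proof}

\subsubsection{Example}
Write $\xi_b=(\xi,\alpha_b)$ and $\chi_b=(\chi,\alpha_b)$. Then $u_{\xi,0}=\xi$, and
$$u_{\xi,1}=\xi[1]+\sum_b\frac{\xi_b}{\chi_b}f_be_b$$
is the dynamical Hamiltonian of~\cite{FMTV}. The first cubic element is
\begin{align*}
u_{\xi,2}={}&\xi[2]+\sum_b\frac{\xi_b}{\chi_b}\bigl(f_b[1]e_b+f_be_b[1]\bigr)-\sum_b\frac{\xi_b}{\chi_b^2}f_b\alpha_be_b\\
&+\sum_{b,c}\frac{\xi_b}{\chi_b(\chi_b+\chi_c)}[f_c,f_b]e_ce_b
+\sum_{\alpha_c<\alpha_b}\frac{\xi_b-\xi_c}{\chi_b(\chi_b-\chi_c)}[e_c,f_b]f_ce_b .
\end{align*}

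\section{Proof of~\ref{reform} (B)}
{\em In this section $\chi$ is regular.}

\subsection{}\label{adinj}
\begin{lem}
For $\gamma>0$ the map $\ad\chi[1]$ is injective on $U(\fn_-[t])_{-\gamma}$.
\end{lem}
\begin{proof}
Symmetrization commutes with derivations, so it suffices to treat $S^p(\fn_-[t])$ for $p\ge1$. Embed this space in $\fn_-^{\otimes p}[t_1,\dots,t_p]$. On the summand $f_{b_1}\otimes\dots\otimes f_{b_p}\,\C[t_1,\dots,t_p]$ our map is multiplication by the non-zero polynomial $-\sum_l(\chi,\alpha_{b_l})t_l$.
\end{proof}

\subsection{}
Suppose that $0\ne X\in\cA_\chi$ and $\HC(X)=0$. Choose $\gamma$ of minimal height $r$ with $X_\gamma\ne0$; then $\gamma>0$. Write
$$X_\gamma=\sum_ly_lq_l,\qquad y_l\in U(\fn_-[t])_{-\gamma},\quad q_l\in\cS\otimes U(\fn_+[t])_\gamma .$$
Grade $U(\fn_-[t])\otimes\cS\otimes U(\fn_+[t])$ by the total power of $t$ in the first factor, and call this the {\em left degree}. Let $d$ be the top left degree of $X_\gamma$. We compare the $\gamma$-components of $XH$ and $HX$. By minimality of $r$, only $X_\gamma$ contributes to them.

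The element $q_lH$ has weight $\gamma$, so its $\gamma$-component has trivial first factor. Hence $(XH)_\gamma$ has left degree at most $d$.

Next, $\hJ_1q_l\subset\hJ_{r+1}$, so to find $(HX)_\gamma$ we may compute $Hy_l$ modulo $\hJ_1$. We have
$$Hy_l=[\chi[1],y_l]+y_l\chi[1]+Cy_l .$$
Since $C$ does not involve $t$, the last two terms do not raise the left degree. So the part of $(HX)_\gamma$ of left degree $d+1$ is obtained by applying $\ad\chi[1]$ to the first factor of the top part of $X_\gamma$. It is non-zero by Lemma~\ref{adinj}.

This contradicts $HX=XH$. Thus (B) holds, and Theorem~\ref{thm1} is proved.\qed

\section{Proof of Theorem~\ref{thm2}}

\subsection{Diagonal form of the Lax matrix}\label{lax}
The space $\mathfrak G=\prod_\nu\fg_{-\nu}\otimes\hF_\nu$ is a Lie algebra. For each $x$ it acts on $\prod_\gamma M_{-\gamma}\otimes\hF_\gamma$ through $M(x\xi)$. The infinite sums involved converge, because $\hF$ is commutative and $\hF_\nu$ tends to zero as $\htt\nu\to+\infty$.

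We have $\cL(z)\in\chi+z^{-1}\mathfrak G[[z^{-1}]]$. For regular $\chi$ the map $\ad\chi$ is invertible on each root space. Solving order by order in $z^{-1}$, we find a unique $Y\in z^{-1}\mathfrak G[[z^{-1}]]$ with zero $\fh$-component such that
$$\bar u(z):=e^{-\ad Y}\cL(z)\in\fh\otimes\hF_0[[z^{-1}]].$$
The components of $\bar u(z)$ are rational in $\chi$ and have no poles at regular $\chi$.

\subsection{Proof of (i)}
By~\ref{reg} we may assume that $\chi$ is generic. Let $\cL(z)$ act through $M(x\xi)$ as $\cL_0+x\cL_1$. Let $\bar\psi_n$ be the symbol of $\psi_n$ in degree $n$, and put $\bar\psi=\sum\bar\psi_nz^{-n}$. By~(\ref{rec}), $\bar\psi$ is the unique solution of $\cL_0\bar\psi=0$, $\eps\bar\psi=1$. The symbols of the $u_{\xi,n}$ are the coefficients of $\eps\cL_1\bar\psi$.

Put $\phi=e^Y(1\otimes1)=\phi_0+x\phi_1+\cdots$. By the definition of $Y$,
$$(\cL_0+x\cL_1)\phi=x\,(\xi,\bar u(z))\,\phi .$$
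At $x=0$ we get $\cL_0\phi_0=0$. Also $\eps\phi_0=1$, so $\phi_0=\bar\psi$. Now take the coefficient of $x$ and apply $\eps$. Since $\eps\cL_0=0$, we obtain $\eps\cL_1\bar\psi=(\xi,\bar u(z))$.\qed

\subsection{Proof of (ii)}
The part of $u_{\xi,n}$ of PBW degree $n+1$ is an element $\sigma_n$ of the completion of $S(\fg)$. It is obtained from the symbol by setting $a[k]=0$ for $k>0$. On such elements $\ev$ is the diagonal embedding, which is injective. So it suffices to prove that $\sigma_1,\sigma_2,\dots$ are algebraically independent.

Grade by the degree in the variables $e_b,f_b$. By~(\ref{rec}), the lowest part of $\sigma_n$ is
$$\sum_b\frac{(\xi,\alpha_b)}{(\chi,\alpha_b)}\,\tau_b^{\,n-1}f_be_b,\qquad\tau_b:=-\frac{\alpha_b}{(\chi,\alpha_b)}\in\fh .$$
This holds for generic $\chi$, and hence for regular $\chi$ by~\ref{reg}.

Since $\fg$ has infinitely many real roots, for any $r$ we can choose $r$ pairwise non-proportional positive roots. Set the other root variables to zero, and specialize the Cartan variables so that the $r$ values $\tau_b$ are distinct. By the Vandermonde determinant, the lowest parts of $\sigma_1,\dots,\sigma_r$ become independent linear forms in the $r$ products $f_be_b$. Hence $\sigma_1,\dots,\sigma_r$ are algebraically independent.\qed

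\section{Baxter operators}\label{baxter}
In this section we prove Theorem~\ref{thm3}\,(i).

\subsection{Notation}
Choose $\xi_i\in\fh$ with $(\xi_i,\alpha_k)=\delta_{ik}$. On $V_\mu$ put
$$R_i(z):=(\xi_i,\chi+\lambda(z))-u_{\xi_i}(z)=m_iz^{-1}+O(z^{-2}).$$
If $\xi$ is orthogonal to all roots, then $u_\xi(z)=(\chi,\xi)+\xi(z)$ acts by $(\xi,\chi+\lambda(z))$. Therefore
$$u(z)=\chi+\lambda(z)-\sum_i\alpha_iR_i(z).$$

The coefficients of $R_i$ commute. So there is a unique Laurent series $Q_i=z^{m_i}(1+O(z^{-1}))$ with $Q_i'=R_iQ_i$, and its coefficients are polynomials in those of $R_i$. We must show that $Q_i$ contains no negative powers of $z$. For this we may assume that the $V_j$ are Verma modules and, by~\ref{reg}, that $\chi$ is generic. If $m_i=0$, then~(\ref{u}) gives $R_i=0$.

\subsection{}\label{one}
\begin{lem}
If $m_i=1$, then $R_i(z)=(z-X_i)^{-1}$ for some $X_i\in\End V_\mu$.
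\end{lem}
\begin{proof}
Grade $\fg$, $M$ and the $V_j$ by the number of occurrences of $f_i$. Let $\fl$ and $\fm$ be the parts of $\fg$ of degrees $0$ and $1$. Let $V^0$ and $V^1$ be the corresponding parts of $V$, so that $V_\mu\subset V^1$.

The space $V^1$ is a direct sum of $N$ subspaces, according to which tensor factor has degree one. Let $Z$ act by $z_j$ on the $j$th subspace, and put $G=(z-Z)^{-1}$. Define
\begin{align*}
A&:V^1\to\fm\otimes V^0,&Av&=\sum_{f_b\in\fm}f_b\otimes e_bv,\\
B&:\fm\otimes V^0\to V^1,&B(a\otimes v')&=av' .
\end{align*}
For $v\in V^1$, $v'\in V^0$ and $a\in\fm$ we have
\begin{gather*}
\sum_{f_b\in\fm}f_b\otimes e_b(z)v=AGv,\qquad a(z)v'=GB(a\otimes v'),\\
\xi_i(z)v=(\xi_i,\lambda(z))v-Gv .
\end{gather*}

Let $\Omega_\fl$ be the Casimir tensor of $\fl$, which acts on $\fm$ by the adjoint action. Invariance of the form gives
$$AGB(a\otimes v')=\sum_{f_b\in\fm}f_b\otimes[e_b,a](z)v'=-\Omega_\fl(z)(a\otimes v').$$

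Let $\overline M$ be the quotient of $M(0)$ induced from the trivial module over $\fl+\fn_+$. Its parts of degrees $0$ and $1$ are $\C$ and $\fm$. The map $y\mapsto(\ad y)\xi_i$ factors through $\overline M$ and is the identity on $\fm$.

Take $v\in V_\mu$. The image of $\psi(z)v$ in $(\overline M\otimes V)[[z^{-1}]]$ has the form $1\otimes v+q$, where $q$ has coefficients in $\fm\otimes V^0$. Formula~(\ref{u}) becomes
$$R_iv=G(v-Bq).$$
Put $D=\ad\chi\otimes1$, which is invertible on $\fm\otimes V^0$. The equation $L_0\psi v=0$ becomes
$$AGv+(D-AGB)q=0,$$
that is, $q=-D^{-1}AR_iv$. Hence $(z-Z)R_iv=v+BD^{-1}AR_iv$. The lemma holds with $X_i=Z+BD^{-1}A$.
\end{proof}

\subsection{Polarization}
We replace $\alpha_i$ by $m_i$ distinct simple roots. This device is taken from V.~Schechtman and Varchenko~\cite{SV}.

\subsubsection{}
Put $n_i=\max(m_i,1)$. Let $\mathfrak c$ have a basis $\kappa_{ip}$, where $i\in I$ and $1\le p\le n_i$. Let $\tilde\fh$ be the orthogonal sum of $\fh$ and the hyperbolic space $\mathfrak c\oplus\mathfrak c^*$. Let $\tilde\fg$ be the algebra of~\ref{contra} with simple roots $\alpha_{ip}=\alpha_i+\kappa_{ip}$. The element $\chi\in\fh$ is generic for $\tilde\fg$.

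The subspace $\mathfrak c$ is central in $\tilde\fg$ and acts by zero on the Verma modules $\widetilde M(\lambda)$ with $\lambda\in\fh$. So these are modules over
$$\fk=(\tilde\fn_-\oplus\fh\oplus\mathfrak c\oplus\tilde\fn_+)/\mathfrak c,$$
and the Casimir tensors of $\tilde\fg$ and $\fk$ act on their products in the same way.

The algebra $\fk$ is $\Lambda$-graded. It is generated by $\fh$ and by elements $e_{ip},f_{ip}$ of weights $\pm\alpha_i$, with $[e_{ip},f_{kq}]=\delta_{ik}\delta_{pq}\alpha_i$. Its form is non-degenerate and satisfies~(\ref{form}), so every non-zero graded ideal of $\fk$ meets $\fh$. Thus $\fk$ is the quotient of the algebra with these generators and relations by the largest graded ideal meeting $\fh$ trivially.

It follows that the group $\Gamma=\prod_iGL(n_i)$ acts on $\fk$: by the standard representations on the $f_{ip}$, by their duals on the $e_{ip}$, and trivially on $\fh$. By~(\ref{form}) it preserves the form.

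\subsubsection{}
Let $\widetilde V=\bigotimes_j\widetilde M(\lambda_j)(z_j)$, and let $\widetilde V_\mu$ be its $\fh$-weight space of weight $\mu$. For $\xi\in\fh$ the group $\Gamma$ commutes with $L_0$, $L_1$ and $\eps$, hence with $u_\xi(z)$. Define $R_i$ and $Q_i$ on $\widetilde V_\mu$ as above, using $\xi_i\in\fh$. They commute with $\Gamma$.

Let $E\subset\widetilde V_\mu$ be the $\tilde\fh$-weight space in which each $f_{ip}$ with $p\le m_i$ occurs once. By Lemma~\ref{one} for $\tilde\fg$, on $E$ we have $R_i=\sum_{p\le m_i}(z-X_{ip})^{-1}$. The $X_{ip}$ commute, by Theorem~\ref{thm1} for $\tilde\fg$. Therefore
$$Q_i|_E=\prod_{p\le m_i}(z-X_{ip}).$$

The space $\widetilde V_\mu$ is a polynomial representation of $\Gamma$ of multidegree $(m_i)$. Every irreducible polynomial representation of $GL(m)$ of degree $m$ has the weight $(1,\dots,1)$. So $E$ generates $\widetilde V_\mu$ under $\Gamma$. The coefficients of negative powers of $z$ in $Q_i$ commute with $\Gamma$ and vanish on $E$, so they vanish on $\widetilde V_\mu$.

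\subsubsection{}
The subalgebra of $\fk$ generated by $\fh$ and the $e_{i1},f_{i1}$ is the sum of $\fh$ and the root spaces of $\tilde\fg$ with roots in the span of the $\alpha_{i1}$. The form is non-degenerate on it, so by~(\ref{form}) it is $\fg$.

This embeds $M(x\xi)\otimes V$ in $\widetilde M(x\xi)\otimes\widetilde V$. The remaining positive root vectors kill each tensor factor of this subspace. Hence $L_0$, $L_1$, $\psi$ and $u_\xi(z)$ for $\tilde\fg$ restrict to those for $\fg$. So $Q_i$ is a polynomial on $V_\mu\subset\widetilde V_\mu$.\qed

\section{Non-regular twists}\label{nonreg}
We prove Theorem~\ref{thm4}, except for~(\ref{eigen}), which is treated in Section~\ref{sbethe}.

\subsection{The zero twist}\label{zero}
The eigenvalues of $C$ on $V_\nu$ have the form $c(\nu')$, where $\nu'\ge\nu$ is a weight of $V$. So for fixed $m_i$, the weight $\mu$ is non-resonant if $\sum_j\lambda_j$ avoids finitely many hyperplanes. If the $V_j$ are integrable, then $V$ is a sum of simple modules with dominant highest weights $\nu'$~\cite[\S10.7]{K}. For dominant $\mu<\nu'$ we have
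$$2c(\nu')-2c(\mu)=(\nu'+\mu+2\rho,\nu'-\mu)>0,$$
so $\mu$ is non-resonant.

Let $\mu$ be non-resonant. Since $C$ commutes with the $e_i$, its generalized eigenspace in $V_\mu$ for the eigenvalue $c(\mu)$ is $\Sing V_\mu$.

\subsubsection{}
Take $\chi=s\eta$, with $\eta$ generic and $s\ne0$. Since $C$ acts by zero on $M(0)$,
\begin{equation}\label{KL}
K_0-zL_0=1\otimes H-\sum_{k\ge1}\Omega[k]z^{-k}.
\end{equation}
Together with $L_0\psi=0$ and~(\ref{inter}), this gives
\begin{equation}\label{sylv}
(1\otimes H)\psi_n-\psi_nH=Y_n,\qquad Y_n:=\sum_{k=1}^n\Omega[k]\psi_{n-k}.
\end{equation}
For $n\ge1$ both $\psi_n$ and $Y_n$ map $V_\mu$ to the finite-dimensional space
$$W:=\bigoplus_{\gamma>0}M_{-\gamma}\otimes V_{\mu+\gamma}.$$

Take a closed disc centred at $c(\mu)$ which contains no other eigenvalue of $C$ on $V_\mu$ and no eigenvalue of $1\otimes C$ on $W$. For small $s$, let $\Pi_s$ be the spectral projector of $H=s\eta[1]+C$ on $V_\mu$ for this disc. It is holomorphic at $s=0$, and $\Pi_0$ projects onto $\Sing V_\mu$. From~(\ref{sylv}) we get
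$$\psi_n\Pi_s=\frac1{2\pi\sqrt{-1}}\oint(1\otimes H-\zeta)^{-1}\,Y_n\Pi_s\,(\zeta-H)^{-1}d\zeta\qquad(n\ge1),$$
where the integral is over the boundary of the disc. By induction on $n$, each $\psi_n\Pi_s$ is holomorphic at $s=0$. Its value there is given, for $v\in\Sing V_\mu$, by
\begin{equation}\label{psi0}
\psi_0v=1\otimes v,\qquad\psi_nv=\bigl(1\otimes C-c(\mu)\bigr)^{-1}\sum_{k=1}^n\Omega[k]\psi_{n-k}v .
\end{equation}

\subsubsection{}
By~(\ref{u}), the operators $u_{\xi,n}\Pi_s$ are holomorphic at $s=0$. For $s\ne0$ they commute with each other and with $\Pi_s$, which is a polynomial in $H$. So their limits are commuting operators on $\Sing V_\mu$. The coefficients of~(\ref{miura}) and the assertions of Theorem~\ref{thm3}\,(i) are polynomial identities in these operators, so they pass to the limit.

\subsection{Twists orthogonal to $\delta$}\label{akns}
Assume the hypotheses of Theorem~\ref{thm4}\,(ii). We claim that $\det L_0|_W$ is a non-zero rational function of $z$.

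We have $L_0=\chi\otimes1+z^{-1}\Omega+O(z^{-2})$. So it suffices to show that the diagonal block of $\Omega$ on the kernel of $\chi\otimes1$ is invertible. This kernel is $(\breve M\otimes V)_\mu$, where $\breve M=\bigoplus_{n\ge1}M_{-n\delta}$. Only $\fh$ and the imaginary root vectors contribute to the block.

The imaginary root vectors commute on $M(0)$, which has level zero. Filter $\breve M$ by the powers of the ideal generated by the negative ones. Then filter each quotient by the kernels of the powers of the ideal generated by the positive ones. This gives a filtration by graded submodules, finite on each weight space, and all imaginary root vectors act by zero on its factors. So the block is triangular, with diagonal entries
$$(-n\delta,\mu+n\delta)=-n(\delta,\mu)\ne0 .$$
This proves the claim.

The formula $\psi v=1\otimes v-(L_0|_W)^{-1}L_0(1\otimes v)$ now shows that $u_\xi(z)=\eps L_1\psi$ is a rational function of $z$ and of the twist, regular at our $\chi$ for almost all $z$. Commutativity and~(\ref{miura}) hold for generic twists, so they hold at $\chi$.

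\section{Bethe vectors}\label{sbethe}

\subsection{}\label{bethe}
Let $m=\sum m_i$, and let $i_1,\dots,i_m$ be a sequence in which each $i$ occurs $m_i$ times. Let $w_1,\dots,w_m$ be distinct points, different from the $z_j$. The {\em Bethe equations} are
$$\Bigl(\alpha_{i_p},\ \chi+\lambda(w_p)-\sum_{q\ne p}\frac{\alpha_{i_q}}{w_p-w_q}\Bigr)=0,\qquad p=1,\dots,m .$$
Let $v_j\in V_j$ be highest weight vectors. The {\em Bethe vector} is
$$\omega=\sum\bigotimes_{j=1}^N\frac{f_{i_{p_1}}\cdots f_{i_{p_r}}v_j}{(w_{p_1}-w_{p_2})\cdots(w_{p_{r-1}}-w_{p_r})(w_{p_r}-z_j)} .$$
The sum is over all arrangements of $1,\dots,m$ into $N$ ordered, possibly empty, lists, and $(p_1,\dots,p_r)$ is the $j$th list.

We use the following theorem from~\cite{SV,RV}; for the Kac--Moody setting see also~\cite{LVY1}. {\em If $\chi=0$ and the Bethe equations hold, then $\fn_+\omega=0$ and}
\begin{equation}\label{quad}
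H_j\omega=\Bigl(\lambda_j,\ \chi+\sum_{l\ne j}\frac{\lambda_l}{z_j-z_l}-\sum_p\frac{\alpha_{i_p}}{z_j-w_p}\Bigr)\omega .
\end{equation}

\subsection{Additional points}
Fix a solution $w$ for the twist $\chi$. The case $m=0$ is clear, so let $m\ge1$. Let $\nu(\zeta)$ be an $\fh$-valued rational function which vanishes at infinity and has simple poles at some new points. Enlarge $V$ by placing at each new point the Verma module whose highest weight is the residue of $\nu$. If $\nu(w_p)=\chi-\chi'$ for all $p$, then $w$ solves the Bethe equations of the enlarged model with twist $\chi'$.

Once the new factors are identified with $M$, the enlarged Bethe vector does not depend on their highest weights. Applying $\eps$ to a new factor gives the Bethe vector without that factor. For new points $z'_1,\dots,z'_m$ put
$$\pi(\zeta)=\prod_p\frac{\zeta-w_p}{\zeta-z'_p}.$$

\subsubsection{}
Formula~(\ref{quad}) holds for every $\chi$ (cf.~\cite{FMTV}). To see this, take $z'_p=ps$, $\nu=(1-\pi)\chi$ and $\chi'=0$. Apply $\eps$ to all new factors in~(\ref{quad}) for the enlarged model, and let $s\to\infty$.

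The new highest weights are $O(s)$, so the new terms of $H_j$ have bounded matrix entries. The components of the Bethe vector with some new factor in $M'$ are $O(1/s)$. Finally $\nu(z_j)\to\chi$. So the limit is~(\ref{quad}) for $\chi$.

\subsection{Proof of~(\ref{eigen})}
Assume first that $\chi$ is generic or is as in Theorem~\ref{thm4}.

\subsubsection{}
Place $M(0)$ at a new point $z$, and let $\tilde\omega(z)\in M\otimes V$ be the Bethe vector. It is regular at $z=\infty$ with value $1\otimes\omega$, and $\eps\tilde\omega=\omega$. By~(\ref{quad}), $L_0\tilde\omega=0$. We claim that
$$\tilde\omega(z)=\psi(z)\omega .$$
For generic $\chi$ and in the case of~\ref{akns}, this holds because $\eps$ is injective on $\Ker L_0$. For $\chi=0$ we have $\fn_+\tilde\omega=0$, so $K_0\tilde\omega=c(\mu)\tilde\omega$. By~(\ref{KL}), the coefficients of $\tilde\omega$ then satisfy~(\ref{psi0}).

\subsubsection{}
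Now take $\chi'=\chi$ and
$$\nu(\zeta)=\frac{\pi(\zeta)}{\pi(z)(\zeta-z)}\,x\xi .$$
This places $M(x\xi)$ at $z$, and $\nu(w_p)=0$. Write~(\ref{quad}) for the Hamiltonian at $z$, and apply $\eps$ to all new factors.

The tensor $\Omega$ on two new factors preserves their total weight. So it contributes the scalar product of their highest weights, which cancels the corresponding term of the eigenvalue. What remains is
$$\eps(L_0+xL_1)\tilde\omega(z)=x\Bigl(\xi,\ \chi+\lambda(z)-\sum_p\frac{\alpha_{i_p}}{z-w_p}\Bigr)\omega .$$
The left side equals $x\,u_\xi(z)\omega$. This proves~(\ref{eigen}) in the cases considered.

\subsubsection{}
Finally, let $\chi$ be regular. Take a generic $\eta$, and put $\chi'=\chi+s\eta$ and $\nu=s(\pi-1)\eta$. By the above, (\ref{eigen}) holds in the enlarged model for all but countably many $s$. By~\ref{reg} it holds for $s=0$. At $s=0$ the new factors are copies of $M(0)$, and applying the homomorphism $\eps$ to them gives~(\ref{eigen}) for $V$. This completes the proofs of Theorems~\ref{thm3} and~\ref{thm4}.\qed

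\end{document}
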